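\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}{Remark}[section]
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\z}{\mathbf z}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title{Wronskians of modular forms and a converse theorem for series for $1/\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every series of Ramanujan's type for $1/\pi$ with algebraic
parameters comes from a point of complex multiplication. In particular, the
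$36$ known rational hypergeometric series are the only ones. We also give a
uniform lower bound for the distance from $1/\pi$ at the other algebraic
points. The proofs use Wronskians of modular forms in many variables.
\end{abstract}

\maketitle

\section{Introduction}

For $\im\tau>0$ put $q=e^{\pi i\tau}$,
$$\vartheta_2(q)=\sum_{k\in\Z}q^{(k+1/2)^2},\quad
\vartheta_3(q)=\sum_{k\in\Z}q^{k^2},\quad
\alpha=\frac{\vartheta_2^4}{\vartheta_3^4},\quad X=4\alpha(1-\alpha).$$
For a polynomial $P$ and $s\in\{\frac12,\frac13,\frac14,\frac16\}$, write
$$S_s(P,z)=\sum_{k=0}^\infty
\frac{\left(\frac12\right)_k(s)_k(1-s)_k}{(k!)^3}\,P(k)z^k .$$
A.~Berkovich, H.H.~Chan and M.J.~Schlosser \cite[Theorem~1.1]{BCS} expressed
Ramanujan's series \cite{Ram} in the classical base $s=\frac12$ by means of the
normalized Wronskian $D_N$ of $\vartheta_3(q)$ and $\vartheta_3(q^N)$. They
showed that for integers $N>2$,
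\begin{equation}\label{BCS}
S_{1/2}\Big(\sqrt N(1-2\alpha_N)k-2D_N\big(e^{-\pi/\sqrt N}\big),\
4\alpha_N(1-\alpha_N)\Big)=\frac1\pi ,
\end{equation}
where $\alpha_N$ is the value of $\alpha$ at $\tau=i\sqrt N$. The two
coefficients in \eqref{BCS} are the values at this point of
$$b(\tau)=(1-2\alpha)\im\tau\quad\text{and}\quad
a(\tau)=\frac1{\vartheta_3^4}\left(\frac1\pi-
4\im\tau\cdot\frac{q}{\vartheta_3}\frac{d\vartheta_3}{dq}\right).$$
It is known that $X$, $a(\tau)$ and $b(\tau)$ are algebraic at every imaginary
quadratic $\tau$ in the region
$\mathcal F=\{|\operatorname{Re}\tau|\le1,\ |\tau|>1\}$, and that they give a
series for $1/\pi$ when $|X|\le1$ (see \cite{BB,Chud,CG}).

Our main result is that there are no other series. Call a polynomial
\emph{telescoping} (for given $s$ and $z$) if it has the form
$$k^3R(k)-z\left(k+\tfrac12\right)(k+s)(k+1-s)R(k+1)$$
with a polynomial $R$. Such a polynomial contributes $0$ to the sum. Recall that
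$X$ maps $\mathcal F$ onto $\C\setminus(\{0\}\cup[1,\infty))$.

\begin{Theorem}\label{main}
Let $z\ne1$ be algebraic with $0<|z|\le1$, and choose $\tau\in\mathcal F$ with
$X=z$. Let $P\in\Qb[k]$, and suppose that $S_{1/2}(P,z)$ converges. Then
$$S_{1/2}(P,z)=\frac1\pi$$
if and only if $\tau$ is imaginary quadratic and $P(k)-a(\tau)-b(\tau)k$ is
telescoping.
\end{Theorem}

For linear $P$ we can say by how much the identity fails. All heights are
absolute logarithmic Weil heights.

\begin{Theorem}\label{measure}
There is an absolute constant $C$ with the following property. Let $z$ and $\tau$
be as in Theorem~\ref{main}, with $\tau$ not quadratic, and let $a,b\in\Qb$.
If $B\ge2$ bounds the degree of $\Q(z,a,b)$ and the heights of $z,a,b$, then
$$\left|S_{1/2}(a+bk,z)-\frac1\pi\right|\ge\exp\left(-B^{C}\right).$$
\end{Theorem}

The necessity of complex multiplication holds in every base, and for the
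Ramanujan--Sato series of \cite{CCL} as well (Theorem~\ref{sato}).
H.~Cohen and J.~Guillera \cite[Section~3]{CG} list the $36$ rational series
which arise at quadratic points. They report that a numerical search found no
others, but make no claim of completeness. J.M.~Campbell, S.~Cooper and D.~Ye
\cite{CCY} also record the question of completeness, and refer to \cite{CGG}
for a partial investigation. We obtain the following answer.

\begin{Corollary}\label{36}
Let $z\in\Q\setminus\{0,1\}$ and $P\in\Q[k]$. If $S_s(P,z)$ converges to a
nonzero algebraic multiple of $1/\pi$, then it is one of the $36$ series in
\cite[Section~3]{CG}, up to a constant factor and a telescoping polynomial.
\end{Corollary}

If one assumes in advance that the coefficient of $k$ is $b(\tau)$, then
$\im\tau$ is algebraic, and for real $z$ Schneider's theorem on $j(\tau)$ shows
that $\tau$ is quadratic (compare \cite[Section~3]{CG}). Without this assumption,
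one has to exclude a quadratic relation between periods.

\begin{Theorem}\label{periods}
Let $\omega$ be a nonzero period of a Weierstrass $\wp$-function with algebraic
invariants and without complex multiplication, and let $\eta$ be the
corresponding quasi-period. Then $\pi$, $\omega^2$, $\omega\eta$ and $\eta^2$ are
linearly independent over $\Qb$.
\end{Theorem}

The closest classical results are D.~Masser's theorem on linear relations
between periods \cite{Mas} and G.V.~Chudnovsky's theorem that $\pi/\omega$ and
$\eta/\omega$ are algebraically independent (see \cite{Wal}). Neither excludes
such a relation. Theorem~\ref{periods} is predicted by Grothendieck's period
conjecture. A general theorem in the direction of that conjecture was announced
in a recent manuscript \cite{OAI}, which we know only through later papers
such as \cite{Wang}. If it covers elliptic curves, it gives another route to our
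qualitative statements. We do not use it, and the period conjecture does not
supply a lower bound such as Theorem~\ref{measure}.

Our proof uses interpolation determinants, a method due to M.~Laurent
\cite{Lau}. Starting from a relation, we form a matrix of special values of
Wronskians on a domain of large dimension. For a suitable elliptic curve,
isogenous to the given one with degree $m^2$, this matrix has large rank. However,
a proportion of about $1/m$ of its Galois conjugates are extremely close to
matrices of much smaller rank. This contradicts the product formula.

In Section~2 we construct the Wronskians, and in Section~3 we study their special
values. Sections~4 and~5 bound the rank from below and from above. In Section~6
we deduce the results stated here.

\section{Wronskians of orthogonal modular forms}

We write $\e(x)=e^{2\pi ix}$. The functions $E_2,E_4,E_6,\Delta$ and $j$ have
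their usual meanings, and $\|\cdot\|$ is the maximum norm.

Let $e_1,e_2$ be the standard basis of $\Q^2$ and let $[\,,]$ be the
determinant. Put $V=\Q^2\otimes\Q^2$ and $V_\Z=\Z^2\otimes\Z^2$, and write $xy$
for $x\otimes y$. We give $V$ the bilinear form $(xx',yy')=-[x,y][x',y']$ and put
$Q(x)=\frac12(x,x)$. A matrix $g$ of positive determinant acts by the isometry
$xy\mapsto(gx)(gy)/\det g$. Let
$$M=1604,\qquad\Lambda=V_\Z\oplus\Z^{M-4},$$
$$Q\Big(\sum x_{ij}e_ie_j,\,y\Big)=x_{12}x_{21}-x_{11}x_{22}-2\sum y_i^2 .$$
We also write a vector $x\in\Lambda_\C$ as $(x_{11},\z(x),d(x))$, where
$\z(x)=(x_{12},x_{21},y)$ and $d(x)=x_{22}$. The integral vectors $\z$ form a
Lorentzian lattice $K$. Let $\mathcal D$ be the cone of isotropic vectors
$$\varpi=t\,(Q(\z),\z,1),\qquad t\ne0,\quad\z=(\tau_1,\tau_2,z_1,\dots,z_{M-4}),$$
with $\im\tau_1>0$ and $Q(\im\z)>0$. It contains $u(\tau_1)u(\tau_2)$, where
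$u(\tau)=\tau e_1+e_2$. Let $G$ be the identity component of
$\operatorname{SO}(\Lambda_\R)$. Let $\Gamma\subset G$ consist of the elements
which preserve $\Lambda$ and act trivially on $\Lambda^\vee/\Lambda$.

The \emph{Wronskian} of $M-1$ functions $\phi_j$ on $\mathcal D$ is
$(2\pi i/t)^{M-2}\det(\partial_i\phi_j)$. Here $\partial_1=t\,\partial/\partial t$,
and the other $\partial_i$ are $(2\pi i)^{-1}$ times the derivatives in the
coordinates of $\z$. It is the quotient of $d\phi_1\wedge\dots\wedge d\phi_{M-1}$
by a $G$-invariant volume form.

\begin{Lemma}\label{forms}
There are $\Gamma$-invariant holomorphic functions
$$f_j=(2\pi i/t)^{k_j}\sum_{l\in K^\vee}c_j(l)\,\e((l,\z)),\qquad 1\le j\le M-1,$$
whose Wronskian is nonzero at some point $\varpi^*=u(\tau_1^*)u(\tau_2^*)$. The
$c_j(l)$ are integers of polynomial growth, supported in the positive cone.
\end{Lemma}

\begin{proof}
Let $\phi_{0,1}$ and $\phi_{-1,2}$ be the standard weak Jacobi forms with integer
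coefficients \cite{EZ}. At $z=0$ the first has the value $12$ and the second has
a simple zero. Put $\phi=\Delta^n\prod_i\phi_{0,1}(\tau_1,z_i)^2$. For large $n$,
the $M-1$ functions
$$\phi,\quad E_4\phi,\quad E_6\phi,\quad
\phi\cdot\phi_{-1,2}(\tau_1,z_i)/\phi_{0,1}(\tau_1,z_i)^2$$
are Jacobi cusp forms of index $2$ in each $z_i$. By V.~Gritsenko's lifting
theorem \cite[Theorem~3.1]{Gri}, a form of this kind with weight $k$ and
coefficients $c(n,l)$ gives the modular form
$$\sum_{n,n'\ge1}\sum_l\sum_{h\mid(n,l,n')}h^{k-1}c(nn'/h^2,l/h)\,
\e(n\tau_1+l\cdot z+n'\tau_2)$$
of weight $k$ for $\Gamma$. We take these lifts, multiplied by $(2\pi i/t)^k$.

Consider their leading terms in $\e(\tau_2)$. The first is a constant times
$t^{-k_1}\phi\,\e(\tau_2)$. The ratios of the others to it are constants times
$t^{-4}E_4$, $t^{-6}E_6$ and $t\phi_{-1,2}/\phi_{0,1}^2$. Together these are local
coordinates at a general point with all $z_i=0$. Hence the Wronskian does not
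vanish identically on that locus.
\end{proof}

For $x\in\Lambda_\C$, let $J_j(\varpi,x)$ be the Wronskian with $f_j$ replaced by
the linear function $\varpi\mapsto(x,\varpi)$. Put $f=(f_j)$ and $J=(J_j)$. Then
$J$ is $\Gamma$-invariant, homogeneous in $\varpi$ and linear in $x$. The
derivatives of the linear function are
\begin{equation}\label{grad}
(x,\varpi)\quad\text{and the entries of}\quad
\frac t{2\pi i}\big(\z(x)-d(x)\z,\ \cdot\ \big).
\end{equation}
In particular $J(\varpi,\varpi)=0$. Near $\varpi^*$ the $f_j$ are local
coordinates, and Cramer's rule gives
\begin{equation}\label{cramer}
y_i(x)-d(x)z_i=\sum_j\beta_{ij}(f(\varpi))J_j(\varpi,x)
\end{equation}
with holomorphic functions $\beta_{ij}$. The Fourier expansions give the usual
moderate growth: $f(\varpi)$ and $J(\varpi,x)/\|x\|$ are bounded by a fixed power of
$$\langle\varpi\rangle=2+\|\varpi\|+(\varpi,\overline\varpi)^{-1}.$$

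\begin{Lemma}\label{reduction}
For each integer $r\ge2$ there is a set $\mathcal H\subset G$ of $O(\log^2r)$
elements with the following properties.
\begin{enumerate}
\item[(a)] For $h\in\mathcal H$ we have $\|h^{\pm1}\|=O(r)$, and there are $O(r^M)$
vectors $x\in\Lambda$ with $\|h^{-1}x\|=O(r)$.
\item[(b)] Let $\iota:V\to\Lambda_\Q$ be an isometric embedding with
$\iota(rV_\Z)\subset\Lambda$ and $\iota(u(i)u(i))\in\mathcal D$. Then $\iota$ is
$\Gamma$-equivalent to $h\kappa|_V$, where $h\in\mathcal H$ and $\kappa$ lies in a
fixed compact subset of $G$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Extend $\iota$ to $\tilde\iota\in G$. By reduction theory
\cite[\S\S12--13]{Bor}, after multiplication by $\Gamma$ we have
$\tilde\iota=h_0h_1\kappa$. Here $h_0$ lies in a fixed finite set of rational
elements of $G$, and $\kappa$ lies in a fixed compact set. The element $h_1$
multiplies $x_{11},x_{12},x_{21},x_{22}$ by $t_1,t_2,t_2^{-1},t_1^{-1}$, and we may
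take $t_1,t_2$ to be powers of $2$.

For $0\ne x\in\Lambda$, the $V$-component of $\tilde\iota^{-1}x$ lies in
$r^{-1}V_\Z$. If it is zero, then $Q(x)\le-1$. Hence
$\|h_1^{-1}h_0^{-1}x\|\gg1/r$. As $h_0^{-1}\Lambda$ is commensurable with
$\Lambda$, this gives $t_i^{\pm1}=O(r)$. The number of vectors in (a) is then
$O\big(r^{M-4}\prod_{i,\pm}(1+rt_i^{\pm1})\big)=O(r^M)$ for $h=h_0h_1$.
\end{proof}

\section{Special values of the Wronskians}

Fix $\tau$ and $W\in\C^\times$ such that $g_4=E_4(\tau)/W^2$ and
$g_6=E_6(\tau)/W^3$ are algebraic. Let $a,b,c\in\Qb$ and put
$$\delta=1-\pi\big(aW+bE_2(\tau)+cE_2(\tau)^2/W\big).$$
Write $u=u(\tau)$, $\mu=\pi iE_2(\tau)/6$ and $u^*=e_1+\mu u$. The vectors
$$p_1=2\pi iW\,uu,\quad p_2=uu^*+u^*u,\quad p_3=\frac{u^*u^*}{2\pi iW},\quad
p_4=e_1e_2-e_2e_1$$
form a basis of $V_\C$ with integral Gram matrix. For $W=1$ they are modular of
weights $-2,0,2,0$: for $\gamma\in\SL_2(\Z)$, the vector $p_j(\gamma\tau)$ is
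$\gamma p_j(\tau)$ times the corresponding automorphy factor. Put
\begin{equation}\label{xi}
v=e_1e_1+p_4,\qquad \xi=\frac a{2i}p_1+\frac{3b}ip_2+\frac{72c}ip_3-\frac12p_4 .
\end{equation}
Direct computation gives
\begin{equation}\label{v}
(\xi,v)=\delta,\qquad v=2\pi iWp_3-\mu p_2+\mu^2uu+p_4 .
\end{equation}
All our theorems will follow from the next statement.

\begin{Proposition}\label{key}
There is an absolute constant $C_0$ with the following property. Let $m$ be a
prime and $L\ge\max(2,\log m)$. Suppose that
\begin{enumerate}
\item[(i)] the degree of $\mathbf F=\Q(i,g_4,g_6,a,b,c)$, the heights of
$g_4,g_6,a,b,c$, and the numbers $|\tau|$ and $1/\im\tau$ are at most $L$;
\item[(ii)] the modular polynomial of level $m^2$, specialized at $j(\tau)$, is
irreducible over $\mathbf F$;
\item[(iii)] $|(\xi,w)|\ge e^{-L}$ for all $w\in V_\Z\setminus\Q v$ with
$\|w\|\le m^5$;
\item[(iv)] $|\delta|\le\exp(-m^{11})$.
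\end{enumerate}
Then $m\le L^{C_0}$.
\end{Proposition}

Until the end of Section~5 we assume (i)--(iv). The letter $C$ denotes absolute
constants, which may change from one occurrence to the next. We may also assume
that $m>L^C$ for any of these constants. By (i) and the formula
$\Delta/W^6=(g_4^3-g_6^2)/1728$, both $|W|^{\pm1}$ and $\|\xi\|$ are at most
$\exp(L^C)$. We put
$$r=m^7,\qquad D=\lceil L^{C_1}\rceil m^9,$$
where the constant $C_1$ will be chosen in Section~4.

A \emph{datum} is a triple $(\iota,g,\nu)$ of the following kind.
\begin{itemize}
\item $\iota$ is an embedding as in Lemma~\ref{reduction}(b), and $r\iota$ induces
an injection $V_\Z/2V_\Z\to\Lambda^\vee/2\Lambda^\vee$.
\item $g$ is a primitive integer matrix of determinant $m^2$.
\item $\nu\in\Lambda$ is orthogonal to $\iota V$, and $|Q(\nu)|\le m^{60}$.
\end{itemize}
Put $\lambda=\iota g$, so that $\lambda(m^9V_\Z)\subset\Lambda$. For any vector
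$\nu\in(\lambda V_\C)^\perp$, define
$$\Xi_\nu x=(x,\lambda\xi)\nu-(x,\nu)\lambda\xi,\qquad
\lambda_\nu=\exp(\Xi_\nu)\lambda .$$
The isometric embedding $\lambda_\nu$ agrees with $\lambda$ on $\xi^\perp$. Finally, put
$$\Phi(\lambda)=\big(f(\lambda p_1),\,J(\lambda p_1,\lambda p_2),\,
J(\lambda p_1,\lambda p_3),\,J(\lambda p_1,\lambda p_4)\big),$$
and for a datum let
$$\Phi_n=\frac{d^n}{ds^n}\Phi(\lambda_{s\nu})\Big|_{s=0},\qquad0\le n\le D .$$
These numbers do not change if $\Gamma$ acts on $(\iota,\nu)$, or if $(\iota,g)$ is
replaced by $(\iota\gamma^{-1},\gamma g)$ with $\gamma\in\SL_2(\Z)$.

\begin{Lemma}\label{arith}
There is a positive integer $n_*\le\exp(L^C)$ such that, for every datum, the
entries of $n_*^{n+1}\Phi_n$ are algebraic integers.

Let $\sigma\in\operatorname{Gal}(\Qb/\Q)$, and let $(\tau^\sigma,W^\sigma)$ be any
pair with invariants $\sigma g_4,\sigma g_6$. For every datum there is a datum
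$(\iota',g',\nu')$ such that $\sigma j(g\tau)=j(g'\tau^\sigma)$ and
$\sigma\Phi_n=\Phi_n'$ for all $n\le D$. Here $\Phi'_n$ is formed from the new datum,
from $\tau^\sigma,W^\sigma$, and from the conjugates of the coefficients of $\xi$ in
\eqref{xi}.
\end{Lemma}

\begin{proof}
Let $\tau$ vary, take $W=1$, and treat the coefficients $\xi_j$ of
$\xi=\sum\xi_jp_j$ as indeterminates. The entries of $\Phi_n$ are polynomials of
degree $n$ in the $\xi_j$. Let $(F_1,F_2,\dots)$ be the list of all their
coefficients, for $n\le D$, together with $j(g\tau)$.

By the modularity of the $p_j$, each coefficient in $\Phi_n$ has an even weight
$O(n+1)$, and the slash action of $\gamma\in\SL_2(\Z)$ replaces $g$ by $g\gamma$.
Restoring $W$ divides a function of weight $w$ by $W^{w/2}$. If
$\gamma\equiv1\pmod{4m^{18}}$, then the isometry which is
$\lambda\gamma\lambda^{-1}$ on $\lambda V$ and the identity on $(\lambda V)^\perp$
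lies in $\Gamma$. So all the $F_i$ have level $4m^{18}$.

We now compute their Fourier expansions. We may assume that $g$ is upper
triangular. By the condition modulo $2$, a primitive vector of $\Lambda$ on the line
$\Q\,\iota(e_1e_1)$ is primitive in $\Lambda^\vee$. By Eichler's criterion
\cite[Proposition~3.3]{GHS}, all such isotropic vectors are $\Gamma$-equivalent. So we
may assume that $\lambda(e_1e_1)=\varrho^{-1}e_1e_1$, and then
$\varrho^{\pm1}\in m^{-9}\Z$. The point $\lambda p_1$ has coordinates
$$t=2\pi i\varrho,\qquad\z=\mathbf x+\tau\mathbf y,$$
where $\mathbf x=\z(\lambda(e_2e_2))/\varrho$ and
$\mathbf y=\z(\lambda(e_1e_2+e_2e_1))/\varrho$ lie in $m^{-18}K$, and $\mathbf y$ is
in the open positive cone. For $x=\lambda p_1,\dots,\lambda p_4,\nu$ we find,
respectively,
\begin{align*}
d(x)/2\pi i&=\varrho,\quad\varrho E_2/6,\quad\varrho E_2^2/144,\quad0,\quad0,\\
\z(x)-d(x)\z&=0,\quad\varrho\mathbf y,\quad\varrho E_2\mathbf y/12,\quad
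\z(\lambda p_4),\quad\z(\nu).
\end{align*}

Let $\mathcal R$ be the ring of series $\sum a_ns^n/n!$ with
$a_n\in(6m)^{-Cn}\Z[E_2,\xi_1,\dots,\xi_4]$. It contains the reciprocals of its
elements with constant term $1$ and the exponentials of those with constant term $0$.
The operator $\Xi_\nu$ acts on the five vectors above by a matrix over
$\Z[\xi_1,\dots,\xi_4]$. Hence the coordinates $t(s),\z(s)$ of $\lambda_{s\nu}p_1$ are
such that $t(s)/t$ and the entries of $2\pi i(\z(s)-\z)$ lie in $\mathcal R$.

Insert this in Lemma~\ref{forms} and \eqref{grad}. We see that the coefficient
functions in $\Phi_n$ are holomorphic at $\infty$, with Fourier coefficients in
$(6m)^{-C(n+1)}\Z[\zeta]$, where $\zeta=\e(1/(4m^{18}))$. Roots of unity enter only
through the factors $\e((l,\mathbf x))$. Thus an automorphism $\zeta\mapsto\zeta^k$,
with $k>0$, has the effect of replacing $\mathbf x$ by $k\mathbf x$.

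This replacement is realized by another datum. Let $\psi$ be the isometry
$(x_{11},\z,d)\mapsto(kx_{11},\z,d/k)$. Take $\psi\iota\psi^{-1}$ and $\psi\nu$, and
multiply the upper right entry of $g$ by $k$. These are integral in the required
sense, because $\iota$ is block triangular and $d(\nu)=0$. They are unchanged modulo
$2$. The function $j(g\tau)$ is also transformed correctly.

The slash action and the cyclotomic automorphisms generate the usual action of the
finite group $\operatorname{GL}_2(\Z/4m^{18}\Z)$ \cite[Chapter~6]{Shi}. So our list has
a finite orbit, and every member of it comes from a datum. The coefficients of the
product of $Y-\sum Y_iF_i$ over this orbit are isobaric elements of
$\Q[E_4,E_6,\Delta^{-1}]$. Evaluate at the given $\tau$, divide by the powers of $W$,
apply $\sigma$, and compare linear factors. This proves algebraicity and the
second assertion.

Similarly, $(6m)^{C(n+1)}$ times a coefficient function in $\Phi_n$ is a root of a monic
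polynomial with isobaric coefficients in $\Z[E_4,E_6,\Delta]$. Since its weight is
$O(n+1)$, the first assertion follows from (i).
\end{proof}

Let $g_0=\left(\begin{smallmatrix}m&0\\1&m\end{smallmatrix}\right)$. Consider the matrix
with entries
\begin{equation}\label{matrix}
\frac{d^n}{ds^n}\,\mathfrak m\big(\Phi(\lambda_{s\nu})\big)\Big|_{s=0}.
\end{equation}
Its columns are indexed by the monomials $\mathfrak m$ of degree at most $D$. Its rows
are indexed by the data $(\iota,g_0,\nu)$ and the integers $0\le n\le D$. Let $\rho$ be
its rank, so that $\rho\le m^C$. By Leibniz's rule, $n_*^{2D}$ times each entry is an
algebraic integer.

\section{A lower bound for the rank}

\begin{Lemma}\label{lower}
Let $M'=M-44$. If $C_1$ is large enough, then $\rho\ge L^{-C}m^{36M'}$.
\end{Lemma}

We first solve an interpolation problem for one of the coordinates $y_i$. We then
show that $M'$ of these coordinates can be chosen independently. Let
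$\epsilon=L^{-C}$, with $C$ large enough for the smallness requirements below, and put
$$R_0=\lfloor\epsilon^2m^9\rfloor,\qquad R=\lfloor\epsilon^2m^6\rfloor,\qquad
T=\lfloor\epsilon m^3\rfloor .$$

\subsection{One coordinate}
Put $w_1=e_1e_2$, $w_2=e_2e_1-e_2e_2/m$ and $w_3=e_2e_2$. The lattice $g_0^{-1}V_\Z$ has
the basis
$$w_3,\quad w_2,\quad w_1-w_3/m,\quad v-(w_1+w_2)/m ,$$
and $m^2v$ is primitive in it. Let $\Lambda_0=rg_0^{-1}V_\Z$. A linear form $y$ which is
integral on $\Lambda_0$ can therefore take any value in $m^{-9}\Z$ at $v$. It stays
integral if we add a form which vanishes at $v$ and maps each $w_i$ into $m^{-6}\Z$.
So there are integral forms $y=y_{\mathbf n}$, for $\mathbf n=(n_0,\dots,n_3)\in\Z^4$, with
$$y(v)=\frac{n_0}{m^9},\qquad y(w_i)=\frac{n_i+s_i}{m^6}\quad(i=1,2,3),$$
where $s_i\in[0,1)$ depends only on $n_0$.

Renumber the $w_i$ so that $|(\xi,w_3)|$ is the largest of the $|(\xi,w_i)|$. Put
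$\theta_0=\delta/(\xi,w_3)$ and $\theta_i=(\xi,w_i)/(\xi,w_3)$ for $i=1,2$. Then
$$x_0=v-\theta_0w_3,\qquad x_1=w_1-\theta_1w_3,\qquad x_2=w_2-\theta_2w_3$$
lie in $\xi^\perp$. By (iii) and (iv), $|(\xi,w_3)|\ge e^{-L}/m$ and
$|\theta_0|\le\exp(-m^{11}/2)$. Applying (iii) to $m(l_1w_1+l_2w_2-lw_3)$ gives
\begin{equation}\label{dio}
\operatorname{dist}(l_1\theta_1+l_2\theta_2,\Z)\ge\exp(-L^C)
\qquad\text{for }0<\max(|l_1|,|l_2|)\le T .
\end{equation}

Consider the following functions of a linear form $y$ on $V_\C$:
\begin{equation}\label{test}
\binom{m^9y(x_0)}{i_0}\binom{m^6y(x_1)}{i_1}\binom{m^6y(x_2)}{i_2}
\e\big(m^6y(l_1x_1+l_2x_2)\big)\,y(w_3)^{i_3}.
\end{equation}
They are bounded by $\exp(L^Cm^9)$ for $\|y\|\le L^C$ when the indices are in the ranges
below. Form the matrix $\mathcal B$ of their $k$-th Taylor coefficients in the variable
$y(w_3)$ at the points $y_{\mathbf n}$, with $y(x_0),y(x_1),y(x_2)$ held fixed. The
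indices are nonnegative integers with
$$i_0,n_0<R_0,\quad i_1,i_2,n_1,n_2<R,\quad l_1,l_2<T,\quad n_3<T^2,\quad i_3,k<m^9 .$$
Thus $\mathcal B$ is square of size $S=R_0R^2T^2m^9\ge L^{-C}m^{36}$, and
$\|y_{\mathbf n}\|=O(\epsilon^2)$.

We claim that at least $S/2$ singular values of $\mathcal B$ are at least
$\exp(-L^Cm^9)$. We may replace $\theta_0$ by $0$, as this changes the entries by at most
$\exp(-m^{10})$. The matrix is then block triangular in $(k,i_3)$ and in $(n_0,i_0)$,
and in the diagonal blocks the first and last factors of \eqref{test} contribute $1$.
In such a block,
$$m^6y(x_i)=n_i+c_i,\qquad c_i=s_i-\theta_i(n_3+s_3)\qquad(i=1,2),$$
so the exponential does not depend on $n_1,n_2$. Taking finite differences in $n_1$ and
$n_2$ makes the block triangular again, with $R^2$ diagonal blocks equal to
$$\big(\e(l_1c_1+l_2c_2)\big)_{n_3,\,(l_1,l_2)} .$$
This is a Vandermonde matrix with nodes $\e(-l_1\theta_1-l_2\theta_2)$, whose columns
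are multiplied by numbers of absolute value at least $e^{-CT}$. By \eqref{dio}, its
determinant has absolute value at least
$$\exp\big(-T^4(CT+L^C)\big)\ge\exp(-T^2L^Cm^9).$$
So the product of all $S$ singular values is at least $\exp(-SL^Cm^9)$. Each of them is at
most $\exp(L^Cm^9)$, and the claim follows.

\subsection{Construction of embeddings}
A tensor product of two real upper triangular matrices gives an isometry $A^*$ of
$V_\R$ with $A^*(uu)=\chi\varpi^*$, where $\|A^*\|$ and $|\chi|^{\pm1}$ are at most $L^C$.
Let $Y_1,\dots,Y_4$ be the coordinates with respect to the basis $g_0^{-1}(e_ie_j)$. The
ten squares $Y_i^2$ and $(Y_i+Y_j)^2$, $i<j$, form a basis of the quadratic forms on
$V$. Let $\Sigma$ be their sum.

Choose a linear map $A$ within $L^C\epsilon^2$ of $A^*$ such that
$$Q(Ax)-Q(x)=2\epsilon^2\Sigma(x)+O(\epsilon^4\|x\|^2).$$
After moving $A$ by $O(1/r)$, we may assume that $rAg_0^{-1}$ is an integer matrix
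congruent to $r$ times the identity modulo $4$.

Now choose $y_1,\dots,y_{M'}$ arbitrarily among the forms $y_{\mathbf n}$ used in
$\mathcal B$. On $\Lambda_0$, the quadratic form
$$\tfrac12\big(Q(Ax)-Q(x)\big)-\sum_{i\le M'}y_i(x)^2$$
has integer coefficients and even cross terms. So it is a combination of the ten squares
with coefficients in $r^{-2}\Z$, and these coefficients lie between $\epsilon^2/2$ and
$2\epsilon^2$. By Lagrange's four squares theorem, it is the sum of the squares of $40$
linear forms $y_{M'+1},\dots,y_{M-4}$ which are integral on $\Lambda_0$ and of size
$O(\epsilon)$. Hence
$$\lambda=(A,y_1,\dots,y_{M-4})$$
is an isometric embedding, and $\lambda(uu)/\chi$ is within $L^C\epsilon$ of $\varpi^*$.
The map $\iota=\lambda g_0^{-1}$ satisfies the conditions for a datum.

The space $(\lambda V)^\perp$ has a basis of vectors $\nu_i\in\Lambda$ of size
$O(m^{18})$, namely $m^{18}$ times the projections of the standard basis of $\Z^{M-4}$.
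Each $\nu=\sum n_i\nu_i$ with $0\le n_i\le D$ gives a datum. The derivatives in these
directions span all partial derivatives of order at most $D$. Therefore every partial
derivative of $\mathfrak m(\Phi(\lambda_\nu))$ at $\nu=0$ of order at most $D$, viewed as
a function of $\mathfrak m$, lies in the row space of \eqref{matrix}.

\subsection{Proof of Lemma~\ref{lower}}
For one of these embeddings and small $\nu\in(\lambda V_\C)^\perp$, put
$\varpi=\lambda_\nu(uu)/\chi$, and let $z_i$ be its coordinates. Define linear forms on
$V_\C$ by
\begin{align*}
\hat y_i(x)&=d(Ax)z_i+\sum_j\beta_{ij}(f(\varpi))J_j(\varpi,\lambda_\nu x)\\
&=y_i(\lambda_\nu x)-\big(d(\lambda_\nu x)-d(Ax)\big)z_i ,
\end{align*}
where the second equality is \eqref{cramer}. We have $\hat y_i=y_i$ at $\nu=0$, and
$\hat y_i(x)=y_i(x)$ for all $\nu$ if $x\in\xi^\perp$.

The differential of $\hat y_i(w_3)$ at $\nu=0$ is $(\xi,w_3)(y_i(\nu)-d(\nu)z_i)$. Here
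$|z_i|\le L^C\epsilon$. Orthogonality to $\lambda V$ shows that the $V$-component of $\nu$
is at most $L^C\epsilon\max_i|y_i(\nu)|$. So the $M-4$ functions $\hat y_i(w_3)$ are local
coordinates in $\nu$. By the inverse function theorem, they are valid on a polydisc of
radius $\exp(-L^C)$.

Choose $M'$ of the functions \eqref{test}, evaluate the $i$-th at $\hat y_i$, and let $H$
be the product. Take the Taylor coefficients of these products in
$\hat y_1(w_3),\dots,\hat y_{M'}(w_3)$, of order less than $m^9$ in each variable, at all
the embeddings constructed above. The resulting matrix is the tensor power
$\mathcal B^{\otimes M'}$. It has at least $(S/2)^{M'}$ singular values which are at least
$\exp(-L^Cm^9)$.

On the other hand, $A$ is the same for all our embeddings. So the first formula for
$\hat y_i$ expresses $H$ as a holomorphic function, independent of $\lambda$, of
$$f(\varpi)\quad\text{and}\quad J(\varpi,\lambda_\nu(e_ie_j)).$$
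These quantities are fixed linear forms in $\Phi(\lambda_\nu)$. The function is bounded by
$\exp(L^Cm^9)$ on a polydisc centred at $(f(\varpi^*),0)$, whose radius is a constant in
the first group of variables and $L^C$ in the second. All the points concerned lie in the
concentric polydisc with one third of these radii.

Replace $H$ by its Taylor polynomial of total degree $D$. By Cauchy's inequalities, this
changes the entries of the tensor power by at most $3^{-D}\exp(L^Cm^9)$, where $C$ does
not depend on $C_1$. If $C_1$ is large, the new matrix still has rank at least
$(S/2)^{M'}$. It is obtained from \eqref{matrix} by taking linear combinations of rows and
of columns, and so $\rho\ge(S/2)^{M'}$. \qed

\section{An upper bound for the rank}

\begin{Lemma}\label{upper}
We have $\rho\le L^Cm^{35M}$.
\end{Lemma}

\begin{proof}
Let $\mathfrak d$ be a nonzero $\rho\times\rho$ minor of \eqref{matrix}. By
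Lemma~\ref{arith}, each conjugate $\sigma\mathfrak d$ is a determinant of the same shape,
formed at $\tau^\sigma$ from data $(\iota',g',\nu')$.

We first bound all the conjugates. Take $\tau^\sigma$ in the standard fundamental domain.
By (i), $\im\tau^\sigma\le L^C$ and $|W^\sigma|^{\pm1}\le\exp(L^C)$. We may take $g'$ with
entries at most $m^2$, and $\iota'=h\kappa|_V$ as in Lemma~\ref{reduction}. The vector
$\kappa^{-1}h^{-1}\nu'$ lies in the definite space $V_\R^\perp$, so $\|\nu'\|\le m^C$. For
$|s|\le\exp(-L^C)$, moderate growth then bounds $\Phi(\lambda_{s\nu'})$ by $\exp(L^C)$. By
Cauchy's inequalities all entries are at most $\exp(L^CD)$, and therefore
\begin{equation}\label{all}
\log|\sigma\mathfrak d|\le\rho L^CD .
\end{equation}

Call $\sigma$ \emph{good} if it fixes $\mathbf F$ and
$\sigma j(g_0\tau)=j(\tau+\beta/m)$ for some integer $1\le\beta<m$. By (ii), $j(g_0\tau)$
has $m(m+1)$ conjugates over $\mathbf F$, and they include these $m-1$ values. So the
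proportion of good $\sigma$ is at least $1/(2Lm)$. For a good $\sigma$ we take
$(\tau^\sigma,W^\sigma)=(\tau,W)$. The roots of the modular polynomial are distinct, so in
every row we may take
$$g'=\begin{pmatrix}m&\beta\\0&m\end{pmatrix}.$$
This matrix fixes $v$, and its action on $V$ is bounded.

For each row write $\lambda=\iota'g'$ and $\iota'=h\kappa|_V$. The vector
$v'=\lambda v=h\kappa v$ satisfies $rv'\in\Lambda$ and $\|h^{-1}v'\|=O(1)$. By
Lemma~\ref{reduction}, there are at most $L^Cr^M$ pairs $(h,v')$. The point
$h^{-1}\lambda(uu)$ satisfies $\langle h^{-1}\lambda(uu)\rangle\le L^C$. We can choose $L^C$
polydiscs in the coordinates $(t,\z)$, on which $\langle\varpi\rangle\le L^C$, such that
the concentric polydiscs with a quarter of the radii cover all such points. Divide the
rows into classes according to $h$, $v'$ and the polydisc.

For $|s|\le\exp(-L^C)$, the point $\varpi_s=h^{-1}\lambda_{s\nu'}(uu)$ stays in the polydisc
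with one third of the radii. Since $\Xi_{\nu'}\lambda v=\delta\nu'$, we also have
$$\|\lambda_{s\nu'}v-v'\|\le|\delta|\exp(L^C).$$
Use \eqref{v} and $J(\varpi,\varpi)=0$ to eliminate $p_3$. This gives
$$\mathfrak m\big(\Phi(\lambda_{s\nu'})\big)=
H_{\mathfrak m}\big(\varpi_s,\lambda_{s\nu'}p_2,\lambda_{s\nu'}p_4\big)
+O\big(|\delta|\exp(L^CD)\big).$$
Here $H_{\mathfrak m}$ depends only on $\mathfrak m$ and the class. It is a polynomial of
degree at most $D$ in its last $2M$ variables. Its coefficients are holomorphic in
$\varpi$ and bounded by $\exp(L^CD)$ on the polydisc.

Put $U=\lceil L^{C_2}\rceil mD\le m^{11}$, and truncate the Taylor series of these
coefficients at total degree $U$. Then differentiate in $s$ at $0$, using Cauchy's
inequalities for the error terms. By (iv), up to errors at most $\exp(L^CD-U)$ in each
entry, all rows of one class lie in a space of dimension at most $(U+1)^M(D+1)^{2M}$.
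This space is spanned by the coefficient vectors of the truncated $H_{\mathfrak m}$. So the
whole matrix is this close to a matrix of rank at most
$$\rho_0=L^Cr^M(U+1)^M(D+1)^{2M}.$$

Suppose that $\rho>2\rho_0$. Then at least half of the singular values are at most
$\exp(L^CD-U)$, and so
$$\log|\sigma\mathfrak d|\le\rho\,(L^CD-U/2)\qquad\text{for good }\sigma .$$
The number $n_*^{2D\rho}\mathfrak d$ is a nonzero algebraic integer. Averaging over $\sigma$
and using \eqref{all}, we obtain
$$0\le L^CD-\frac U{4Lm},$$
with $C$ independent of $C_2$. This is false if $C_2$ is large enough. Hence
$\rho\le2\rho_0\le L^Cm^{(7+10+18)M}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We have $36M'=56160$ and $35M=56140$. Lemmas~\ref{lower} and~\ref{upper} therefore give
$m^{20}\le L^C$.
\end{proof}

\section{Series for $1/\pi$ and complex multiplication}

We use the following known results. In (A)--(C) the elliptic curve is defined over $\Qb$
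and has no complex multiplication.

\begin{enumerate}
\item[(A)] If the degree of a field of definition and the height of $j(\tau)$ are at most
$B\ge2$, then for primes $m>B^C$ the Galois image on the $m$-torsion contains
$\SL_2(\Z/m\Z)$ \cite{MW}. The $m$-adic image then contains $\SL_2(\Z_m)$
\cite[Chapter~IV, \S3.4]{Ser}. So Galois permutes the cyclic subgroups of order $m^2$
transitively, and (ii) holds over that field.
\item[(B)] The periods and quasi-periods $\omega_1,\omega_2,\eta_1,\eta_2$ are linearly
independent over $\Qb$ \cite[Theorem~II]{Mas}.
\item[(C)] If $|\tau|$, $1/\im\tau$ and the degrees and heights of $j(\tau)$ and of
$\gamma\in\Qb$ are at most $B\ge2$, then $|\tau-\gamma|\ge\exp(-B^C)$. This is
\cite[Th\'eor\`eme~2.1]{Dav} applied to $\omega_2-\gamma\omega_1$.
\item[(D)] Gel'fond's criterion \cite{Bro}: suppose that for all large $n$ there is a
nonzero $P_n\in\Z[Y]$, of bounded degree and logarithmic height $O(n)$, with
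$|P_n(\tau')|\le e^{-n^2/2}$. Then $\tau'$ is algebraic.
\item[(E)] Schneider's theorem: $\eta/\omega$ is transcendental for every elliptic curve
over $\Qb$ (see \cite{Wal}).
\end{enumerate}

For $\tau$ and $W$ as in Section~3, the lattice $2\pi i\sqrt W(\Z\tau+\Z)$ has the algebraic
invariants $g_4/12$ and $-g_6/216$. Its periods and quasi-periods satisfy
\begin{equation}\label{dict}
2\pi i\sqrt W\,u=\omega_2e_1+\omega_1e_2,\qquad u^*/\sqrt W=-(\eta_2e_1+\eta_1e_2).
\end{equation}

\begin{Theorem}\label{modular}
Let $\tau,W,g_4,g_6,a,b,c$ be as in Section~3, with $\tau$ not quadratic.
\begin{enumerate}
\item[(a)] We have $aW+bE_2(\tau)+cE_2(\tau)^2/W\ne1/\pi$.
\item[(b)] Let $B\ge2$ bound $|\tau|$, $1/\im\tau$, the degree of $\Q(g_4,g_6,a,b)$ and the
heights of $g_4,g_6,a,b$. Then
$$|aW+bE_2(\tau)-1/\pi|\ge\exp(-B^C).$$
\end{enumerate}
\end{Theorem}

\begin{proof}
For $\tau',\tau''\in\C$ put
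$$\xi(\tau',\tau'')=\tfrac12\big(u(\tau')u(\tau'')+u(\tau'')u(\tau')-p_4\big).$$
For $w=\sum w_{ij}e_ie_j$ we have
\begin{equation}\label{poly}
(\xi(\tau',\tau''),w)=-w_{11}+\frac{w_{12}-w_{21}}2
+\frac{w_{12}+w_{21}}2(\tau'+\tau'')-w_{22}\tau'\tau''.
\end{equation}
If the difference $\tau'-\tau''$ is fixed, this is a polynomial in $\tau'$ of degree at most
$2$. It is the zero polynomial only when $w$ is a multiple of $v$.

(a) Suppose that $\delta=0$. Factoring a binary quadratic form, we can write
$$\xi+\tfrac12p_4=(U'U''+U''U')/2\pi i,$$
where $U'$ and $U''$ are algebraic combinations of the two vectors in \eqref{dict}. By
$(\xi,v)=0$, the product of their $e_2$-coordinates is $\pi i$. Hence
$\xi=\xi(\tau',\tau'')$, where $\tau'$ and $\tau''$ are the ratios of the coordinates of $U'$
and $U''$. The difference $\tau'-\tau''=[U',U'']/\pi i$ is algebraic, because $[u^*,u]=1$.
By (B), $\tau'$ is transcendental.

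Apply (D) to the norms of the polynomials \eqref{poly}, with denominators cleared. It shows
that for infinitely many $n$ we have $|(\xi,w)|\ge e^{-n^2}$ for all
$w\in V_\Z\setminus\Q v$ with $\|w\|\le2^{5n+5}$. For such an $n$, take $L=n^2$ and a prime
$m$ between $2^n$ and $2^{n+1}$. By (A), the hypotheses of Proposition~\ref{key} hold when $n$
is large. The conclusion $2^n\le n^{2C_0}$ is absurd.

(b) Take $c=0$. Then \eqref{xi} gives
$$\xi=\xi(\tau,\tau-6ib)-\delta\,uu .$$
Choose a prime $m$ between $B^{C_3}$ and $2B^{C_3}$, and suppose that
$|\delta|\le\exp(-m^{11})$. Factor \eqref{poly} and apply (C) to its roots. If $C_3$ is large,
this shows that (iii) holds with $L=(B\log m)^C$, where $C$ does not depend on $C_3$.
Conditions (i) and (ii) also hold, the latter by (A). But $m>L^{C_0}$ if $C_3$ is a large
enough absolute constant. This contradicts Proposition~\ref{key}, and so
$|\delta|>\exp(-m^{11})$.
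\end{proof}

\begin{proof}[Proof of Theorem~\ref{periods}]
We may assume that $\omega=\omega_1$. By \eqref{dict},
$$\omega^2=-4\pi^2W,\qquad\omega\eta=\frac{\pi^2E_2}3,\qquad\eta^2=-\frac{\pi^2E_2^2}{36W}.$$
These three numbers are linearly independent by (E). By Theorem~\ref{modular}(a), $\pi$ is
not in their span.
\end{proof}

The next theorem applies to the series obtained by expanding a modular form $Z$ of weight
$2$ in powers of a modular function $X$, as in \cite{CCL}.

\begin{Theorem}\label{sato}
Let $X$ and $Z$ be holomorphic near $\tau$, with $X$ and $E_4/Z^2$ algebraic over $\Qb(j)$.
Suppose that $X(\tau)$ is algebraic, and that $X$, $X'$ and $Z$ do not vanish at $\tau$. Put
$\Theta=X\,d/dX$. Then the values of $Z$, $\Theta Z$ and $\Theta^2Z$ at $\tau$ are linearly
independent over $\Qb$. If $(P(\Theta)Z)(\tau)=1/\pi$ for some $P\in\Qb[k]$, then $\tau$ is
imaginary quadratic.
\end{Theorem}

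\begin{proof}
The number $j(\tau)$ is algebraic. Let $\mathcal O$ be the ring of functions holomorphic
near $\tau$ and algebraic over $\Qb(j)$. Their values at $\tau$ are algebraic. The ring
contains $E_4/Z^2$ and $E_6/Z^3$, so we may take $W=Z(\tau)$.

Put $\partial=(2\pi iZ)^{-1}d/d\tau$ and $E=E_2/Z$. By Ramanujan's differential equations,
$\partial$ preserves $\mathcal O$, and
$$\frac{\partial Z}Z\in\frac E6+\mathcal O,\qquad
\partial E\in-\frac{E^2}{12}+\mathcal OE+\mathcal O .$$
Thus $\partial(ZE^i)$ equals $\frac{2-i}{12}ZE^{i+1}$ plus terms of lower degree in $E$. Also,
$\Theta$ is $\partial$ times a unit of $\mathcal O$. It follows that every $\Theta^nZ$ lies in
$\mathcal OZ+\mathcal OZE+\mathcal OZE^2$, and that $Z,\Theta Z,\Theta^2Z$ is a basis of this
module. The two assertions now follow from (E) and Theorem~\ref{modular}(a).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{measure}]
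Take $Z=\vartheta_3^4$ and $X=4\alpha(1-\alpha)$. On $\mathcal F$ we have the classical
identities (see \cite{BB,BCS})
$$Z={}_3F_2\left(\tfrac12,\tfrac12,\tfrac12;1,1;X\right),\qquad
q\frac{dX}{dq}=(1-2\alpha)XZ,$$
$$\frac qZ\frac{dZ}{dq}=\frac{E_2-(1-2\alpha)Z}3,$$
$$E_4=(1-\alpha+\alpha^2)Z^2,\qquad E_6=(1+\alpha)(1-\alpha/2)(1-2\alpha)Z^3 .$$
A convergent series $S_{1/2}(P,z)$ equals $(P(\Theta)Z)(\tau)$; for $|z|=1$ this follows from
Abel's theorem. In particular,
\begin{equation}\label{linear}
S_{1/2}(a+bk,z)=\Big(a-\frac b3\Big)Z+\frac{b}{3(1-2\alpha)}E_2 .
\end{equation}
For $a=a(\tau)$ and $b=b(\tau)$ the right side is $1/\pi$. If $\tau$ is quadratic, then
$b(\tau)$ is algebraic. So is
$$a(\tau)=\frac{b(\tau)}3-\frac{\im\tau}{3Z}\Big(E_2-\frac3{\pi\im\tau}\Big),$$
by the theory of complex multiplication \cite[Appendix~1]{Mas}.

By the hypergeometric differential equation, $(P(\Theta)Z)(\tau)=0$ for telescoping $P$. This
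proves the sufficiency in Theorem~\ref{main}. Conversely, suppose that the sum is $1/\pi$.
Then $\tau$ is quadratic by Theorem~\ref{sato}. Since $z\ne1$, the polynomial
$P-a(\tau)-b(\tau)k$ differs by a telescoping polynomial from some $P_0\in\Qb[k]$ of degree at
most $2$. We have $(P_0(\Theta)Z)(\tau)=0$, and so $P_0=0$ by Theorem~\ref{sato}.

For Theorem~\ref{measure}, note that $0<|z|\le1$ gives
$1\ll\im\tau\ll1+\log|z|^{-1}\ll B^2$. The field $\Q(\alpha,a,b)$ has degree at most $2B$. The
invariants $g_4,g_6$ for $W=Z$ and the coefficients in \eqref{linear} have height $O(B)$. Now
apply Theorem~\ref{modular}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{36}]
For each of the four values of $s$, the series $S_s(1,X)$ is the expansion of a form $Z$ of
weight $2$ in a Hauptmodul $X$ \cite[Section~2]{CG}. The hypotheses of Theorem~\ref{sato} hold
at every algebraic $z\ne0,1$ in the closed unit disc. Hence $z$ is the value of $X$ at a
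quadratic point. The rational values of this kind are all known, by the solution of the class
number problem and its extensions. Those in the disc, other than $0$ and $1$, are the arguments
of the $36$ series \cite[Section~3]{CG}.

Reduce $P$ modulo telescoping polynomials to degree at most $2$. By the linear independence in
Theorem~\ref{sato}, the result is proportional to the listed polynomial.
\end{proof}

For example, the only rational series in the classical base are those for
$z=-1,-\frac18,\frac14,\frac1{64}$, with $P=4k+1$, $6k+1$, $6k+1$ and $42k+5$, respectively.

\begin{Remark}{\rm
We have not computed the exponent in Theorem~\ref{measure}, and we have proved that bound only
for linear $P$. Our argument does not give the algebraic independence of $\pi$, $\omega$ and
$\eta$ which the period conjecture predicts for curves without complex multiplication. That
stronger statement would also exclude, at such points, sums equal to a nonzero algebraic
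multiple of any other power of $\pi$.}
\end{Remark}

\end{document}
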